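\documentclass{amsart}
\usepackage[margin=1.5in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mbb}[1]{\mathbb{#1}}
\newcommand{\mr}[1]{\mathrm{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Emax}{\mathcal{E}_{\mathrm{max}}}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\trdeg}{trdeg}

\numberwithin{equation}{subsubsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
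\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{example}[subsubsection]{Example}

\title[Finiteness across the very special locus]{Cohomological finiteness across the very special locus in moduli of local shtukas with one leg}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a quasi-compact open subset of a $d$-dimensional infinite level moduli space of mixed characteristic local shtukas with one leg and fixed determinant, and let $e$ be the dimension of the very special locus of $V$. We show that the mod $\ell$ cohomology of $V$, with or without compact supports, is finite dimensional outside the degrees $[d-e,d+e]$. This holds for every reductive group, isocrystal and cocharacter, and carries the finiteness predicted by Howe's cohomological smoothness conjecture across the very special locus. Both ends of the interval are attained near every very special point of a basic local Shimura variety and, for arbitrary data, near every very special point with no nilpotent infinitesimal automorphisms.
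\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix a finite extension $E/\mbb{Q}_p$, a connected reductive group $G/E$, a geometric conjugacy class of cocharacters $[\mu]$, and an element $b\in G(\breve E)$ with class in $B(G,[\mu^{-1}])$. The modifications $\mc{E}_1\dashrightarrow\mc{E}_b$ of type $[\mu]$ on the Fargues--Fontaine curve form a diamond $\M_{b,[\mu]}$, the infinite level moduli space of local shtukas with one leg \cite{SW}. For minuscule $[\mu]$ it is an infinite level local Shimura variety. Let $C/\mbb{C}_p$ be complete and algebraically closed. Following \cite{Howe}, we fix the determinant $\tau$ of the modification, and we write $\M=\M^\tau_{b,[\mu]}$ for the resulting diamond over $\Spd C$, which we assume is non-empty. It has period maps to Schubert cells,
\[ \pi_{\Hdg}:\M\to Y:=\Gr_{[\mu],C}\quad\textrm{and}\quad \pi_{\HT}:\M\to\Gr_{[\mu^{-1}],C}. \]
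The first is a $\ul{G^\der(E)}$-torsor over an open subset of $Y$, and $Y$ is cohomologically smooth of dimension $d=\langle 2\rho,\mu\rangle$.

Let $\ell\neq p$ be a prime and put $\Lambda=\overline{\mbb{F}}_\ell$. At finite level, quasi-compact open subsets have finite dimensional cohomology with coefficients in $\Lambda$. At infinite level this can fail. Weinstein \cite{Weinstein} found that it survives on the Lubin--Tate curve away from the CM points. Ivanov and Weinstein \cite{IW} explained this by proving that a basic Rapoport--Zink space of EL type is cohomologically smooth away from the points with extra endomorphisms. Howe \cite{Howe} defined a closed \emph{very special locus} in every $\M$, conjectured that its complement is cohomologically smooth, and proved this for all Rapoport--Zink spaces of EL type. All of these results concern open sets that avoid the very special locus.

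In this work we prove a finiteness theorem for \emph{every} quasi-compact open subset of $\M$, for all $(G,b,[\mu])$. The very special locus can only affect the cohomology in a range of degrees determined by its dimension. We then show that this range is optimal at a large class of very special points, which includes points of non-basic and of non-minuscule spaces.

\subsection{A bound and its sharpness}

\subsubsection{}Let $\mf{g}=\Lie G^\der$, a Lie algebra over $E$. For a rank one geometric point $z$ of $\M$, let $\mf{s}_z\subseteq\mf{g}$ be the Lie algebra of the stabilizer of $\pi_\HT(z)$ in $G^\der(E)$. By \cite[Proposition 2.3.5]{Howe}, $z$ is very special exactly when $\mf{s}_z\neq0$.

For a rank one point $z$ of a locally spatial diamond over $C$, consider the extensions $C'/C$ such that $z$ is represented by a $C'$-point. Let $\trdeg(z)$ be the least transcendence degree of the residue field of such a $C'$ over that of $C$. The maximum of $\trdeg$ on a rigid space is its dimension. For $V\subseteq\M$ open, the dimension of the very special locus of $V$ is
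\[ e(V):=\sup\{\trdeg(z): z\in V \textrm{ is a very special rank one point}\}. \]
It is $-\infty$ if there are no such points.

\begin{theorem}\label{thm.range}(see Propositions \ref{prop.smooth} and \ref{prop.purity})
Let $(G,b,[\mu])$ be arbitrary.
\begin{enumerate}
\item The complement of the very special locus in $\M$ is cohomologically smooth over $\Spd C$.
\item For every quasi-compact open $V\subseteq\M$, the spaces $H^i(V,\Lambda)$ and $H^i_c(V,\Lambda)$ are finite dimensional whenever $|i-d|>e(V)$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Conjecture 1.1.4]{Howe}. Its proof is short, and it is the input for part (2), which is our main finiteness result. The next theorem goes in the opposite direction.

\begin{theorem}\label{thm.sharp}(see \S\ref{ss.dimension})
Let $z\in\M(C)$ be very special. The following hold for every sufficiently small quasi-compact open neighborhood $V$ of $z$.
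\begin{enumerate}
\item If $\mf{s}_z$ contains an element that is not nilpotent, then $H^*(V,\Lambda)$ is infinite dimensional. In particular, no neighborhood of $z$ is $\ell$-cohomologically smooth.
\item Suppose that $\mf{s}_z$ contains no non-zero nilpotent element, or that $b$ is basic and $[\mu]$ is minuscule. Then $H^{d-e(V)}(V,\Lambda)$ and $H_c^{d+e(V)}(V,\Lambda)$ are infinite dimensional.
\end{enumerate}
\end{theorem}

Since $C$ is arbitrary, this applies to any rank one geometric point after base change. In case (2), the number $e(V)$ is the maximum over $0\neq\xi\in\mf{s}_z$ of an integer $e(z,\xi)$, which is the degree of an explicit vector bundle (\S\ref{sss.e}).

\begin{example}
Take the Lubin--Tate tower of height $n\geq2$, so that $d=n-1$, and let $k$ be the smallest prime factor of $n$. An endomorphism generating a field of degree $m$ has $e(z,\xi)=n/m-1$. Thus every quasi-compact open subset of $\M$ has finite dimensional cohomology in degrees $i<n-n/k$, and some have infinite dimensional cohomology in degree $n-n/k$. If $n$ is prime, only the middle cohomology can be infinite dimensional.
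\end{example}

\begin{example}
Take $G=\GL_n/\mbb{Q}_p$ and $[\mu]$ minuscule. Let $z$ correspond to a product of two $p$-divisible groups with isoclinic special fibers, of dimensions $d_1,d_2$ and codimensions $c_1,c_2$, and suppose the product has endomorphism algebra $\mbb{Q}_p\times\mbb{Q}_p$. If the two slopes differ then $b$ is not basic. The first degree in which a small neighborhood of $z$ has infinite dimensional cohomology is $2\min(c_1d_2,c_2d_1)$.
\end{example}

\begin{remark}
I expect the conclusion of Theorem \ref{thm.sharp}(2) to hold at every very special point, but I do not prove this. In particular, when $b$ is non-basic or $[\mu]$ is non-minuscule, the failure of smoothness is not established here at points where $\mf{s}_z$ consists of nilpotent elements. Our method sees only the second order behavior of $\M$ along the very special locus.
\end{remark}

\subsection{Stationary phase and proof strategy}
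The torsor $\pi_\Hdg$ behaves like a phase function on $Y$ whose critical locus is the very special locus. From this point of view, Theorem \ref{thm.range}(2) is an analog of the connectivity theorem of Kato and Matsumoto \cite{KM} for Milnor fibers.

In \S\ref{s.smooth} we prove Theorem \ref{thm.range}(1). As in \cite{IW,Howe}, we apply the Jacobian criterion of Fargues and Scholze \cite{FS}. We build the required scheme from the wonderful compactification, in the manner of the description of Hecke stacks by the Vinberg monoid (cf.\ \cite{FN}).

In \S\ref{s.range} we prove Theorem \ref{thm.range}(2). In the lowest degree where finiteness fails, the failure is measured by a section of a sheaf, and by part (1) this section is supported on the very special locus. A Hartogs argument at a point of maximal transcendence degree then bounds the dimension of its support from below.

In \S\ref{s.analysis} we prove Theorem \ref{thm.sharp}. An element $\xi\in\mf{s}_z$ defines a weighted deformation of $G$ to a normal cone, and hence a degeneration of $\M$. In the limit we find an $\ul{E}$-torsor over a Banach--Colmez space, defined by a quadratic form. We study its cohomology as one computes the absolute value of a Gauss sum, and we specialize the resulting classes back to $\M$.

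\begin{remark}
The deformation to the normal cone is modeled on \cite[\S IV.4]{FS}, its weights are those of Yu's construction \cite{Yu}, and the character sheaves we use are those of the Fourier transform of \cite{AL}. The classes we produce are relatives of those carried by the special affinoids of \cite{Weinstein,BW} in the Lubin--Tate tower, and of \cite{Takaya} around unramified CM points of basic local Shimura varieties. Detecting such classes through the map from compactly supported to ordinary cohomology is the method of Mieda \cite{Mieda}. For the modular curve, the smooth locus was determined exactly in \cite[Corollary 1.0.2]{IW}.
\end{remark}

\section{The non-very-special locus}\label{s.smooth}
In this section we fix notation and prove Theorem \ref{thm.range}(1) (see Proposition \ref{prop.smooth}).

\subsection{Setup}

\subsubsection{}Let $X$ be the Fargues--Fontaine curve of $E$ and $C^\flat$, with its point $\infty$. Let $B^+$ be the completed local ring at $\infty$, let $t$ be a uniformizer, and put $B=B^+[1/t]$ and $B_e=\mc{O}(X\setminus\infty)$. Then $B=B_e+B^+$. We write $\mbb{B}^+,\mbb{B},\mbb{B}_e$ for the corresponding $v$-sheaves over $\Spd C$, so that $\mbb{B}_e\cap\mbb{B}^+=\ul{E}$. We put $L^+G=G(\mbb{B}^+)$. For a vector bundle $\mc{F}$ on $X$, we write $\BC(\mc{F})$ for its $v$-sheaf of sections and $\mc{F}^{>0}$ for its part of positive slopes.

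Cohomology has coefficients in $\Lambda$ unless a sheaf is named. We use two facts from \cite{ECD} throughout.
\begin{itemize}
\item Quasi-compact separated \'etale maps and \'etale cohomology are compatible with cofiltered limits of spatial diamonds \cite[Propositions 11.23, 14.9]{ECD}. In particular, pullback along a torsor under a pro-$p$ group is injective on cohomology.
\item If $f$ is separated and cohomologically smooth, then $Rf^!=\omega_f\otimes f^*$ with $\omega_f$ invertible. If $f$ is also quasi-compact, then $Rf_!$ preserves perfect-constructible complexes \cite[Proposition 23.12]{ECD}.
\end{itemize}

\subsubsection{}\label{sss.adjoint}
The map from $\M$ to the analogous space for $G^{\mr{ad}}$ is \'etale. Indeed, over an open subset of $Y$ it is a map of torsors along $G^\der(E)\to G^{\mr{ad}}(E)$, which has finite kernel and open image. It is therefore an isomorphism near any $C$-point, and it does not change $\mf{s}_z$. We may and do assume that $G$ is adjoint, except in \S\ref{s.range}.

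A point $z\in\M(C)$ identifies $\ad\mc{E}_b$ with a modification $\mf{g}_z$ of $\mf{g}\otimes\mc{O}_X$, given by a lattice $\mf{g}_z^+\subseteq\mf{g}\otimes B$. Put $\mf{g}^+=\mf{g}\otimes B^+$ and $\Emax=\mf{g}\otimes\mc{O}_X+\mf{g}_z$. Both $\mf{g}^+$ and $\mf{g}_z^+$ are self-dual for the Killing form $\langle\, ,\rangle$. The last assertion of the next lemma is \cite[Proposition 2.3.5]{Howe}.

\begin{lemma}\label{lem.s}
We have $\mf{s}_z=\mf{g}\cap\mf{g}_z^+$, and $\mf{s}_z$ contains the semisimple and nilpotent parts of its elements. The slopes of $\Emax$ are all positive if and only if $\mf{s}_z=0$.
\end{lemma}
\begin{proof}
Let $R\subseteq\mr{End}_E(\mf{g})$ be the subalgebra preserving $\mf{g}_z^+$. The stabilizer of $\pi_\HT(z)$ is $G(E)\cap R^\times$, so $\mf{s}_z=\{\xi:\ad\xi\in R\}=\mf{g}\cap\mf{g}_z^+$. The Jordan components of $\ad\xi$ are polynomials in $\ad\xi$, which gives the second claim. Finally, $\Emax$ contains a trivial bundle of the same rank, so its slopes are non-negative. They are positive unless there is a non-zero map $\Emax\to\mc{O}_X$. The maps $\Emax\to\mc{O}_X$ are the $\langle\xi,-\rangle$ with $\xi\in\mf{g}\cap\mf{g}_z^+$.
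\end{proof}

\subsection{Construction of a smooth scheme}

\begin{proposition}\label{prop.smooth}
There is a smooth quasi-projective scheme $Z/X$ whose moduli of sections is $\M$, and whose relative tangent bundle pulls back to $\Emax$ at each geometric point of $\M$. Consequently the non-very-special locus is cohomologically smooth.
\end{proposition}
\begin{proof}
Let $\overline{G}$ be the wonderful compactification of $G$ \cite[\S6.1]{BK}, and let $\Delta$ be the finite \'etale $E$-scheme of simple roots. Over $\overline{E}$, the boundary is a normal crossings divisor $\sum_{\alpha\in\Delta}D_\alpha$. A maximal torus embeds in $\mbb{A}^\Delta$ by the simple roots, and its inclusion in $G$ extends to $\mbb{A}^\Delta\to\overline{G}$. The action map
\[ G\times\mbb{A}^\Delta\times G\to\overline{G} \]
is smooth and surjective, and pulls the $D_\alpha$ back to the coordinate hyperplanes. The boundary therefore defines a smooth $G\times G$-invariant morphism $\overline{G}\to\Theta:=\mr{Res}_{\Delta/E}[\mbb{A}^1/\mbb{G}_m]$. Its relative tangent bundle is the logarithmic tangent bundle, which is generated by $\mf{g}\oplus\mf{g}$.

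Let $\nu_0$ be the dominant cocharacter such that a modification has type $[\mu]$ exactly when, in local trivializations at $\infty$, it lies locally in $L^+G\cdot\nu_0(t)\cdot L^+G$. The fiber of $X\times_E\Delta$ over $\infty$ consists of one point $\infty_\alpha$ for each simple root. The divisor $D_\mu=\sum_\alpha\langle\alpha,\nu_0\rangle\infty_\alpha$ defines a map $X\to\Theta$. Put
\[ \overline{\mc{E}}_b=\mc{E}_b\times^G\overline{G},\qquad Z=\overline{\mc{E}}_b\times_{\Theta\times X}X. \]
Then $Z$ is smooth over $X$. It is affine over the projective $X$-scheme $\overline{\mc{E}}_b$, so it is quasi-projective.

Let $S$ be affinoid perfectoid over $C$. Since $D_\mu$ remains a Cartier divisor on the relative curve, a section of $Z$ over $X_S$ is the same as a section of $\overline{\mc{E}}_b$ along which the boundary pulls back to $D_\mu$. By GAGA, it does not matter whether we use the algebraic or the adic curve. Away from $\infty$, such a section is an isomorphism $\mc{E}_1\to\mc{E}_b$. At $\infty$, it is a $\mbb{B}^+(S)$-point of $\overline{G}$, which lifts \'etale locally on $S$ along the action map. The condition on the boundary then says that it lies in $L^+G\cdot\nu_0(t)\cdot L^+G$. Conversely, $\nu_0(t)$ is a $\mbb{B}^+$-point of $\mbb{A}^\Delta$, so by Beauville--Laszlo gluing a modification of type $[\mu]$ extends uniquely to such a section. Hence $\M$ is the moduli of sections of $Z$.

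The pullback of $T_{Z/X}$ along a section $z$ is a vector bundle quotient of $(\mf{g}\otimes\mc{O}_X)\oplus\mf{g}_z$, and away from $\infty$ each summand maps to it isomorphically. It is therefore $\Emax$. The Jacobian criterion \cite[Theorem IV.4.2]{FS} says that the locus where this bundle has positive slopes is open and cohomologically smooth. We conclude by Lemma \ref{lem.s}.
\end{proof}

\subsection{Coordinates}

\subsubsection{}\label{sss.coordinates}
Fix $z\in\M(C)$, and use it to trivialize $\mc{E}_b$ away from $\infty$. By the Cartan decomposition, $\pi_\HT(z)=\nu(t)L^+G$ for a cocharacter $\nu$ of $G_{B^+}$. Then $z$ becomes the point $1$ of
\[ \M=\{u\in G(\mbb{B}_e): uL^+G\in Y\},\qquad Y=\nu(t)L^+G\,\nu(t)^{-1}\cdot L^+G/L^+G. \]
Let $\mf{g}^+=\bigoplus\mf{g}_i$ be the weight decomposition for $\nu$, so that $\mf{g}_z^+=\bigoplus t^i\mf{g}_i$. Put
\[ \mf{n}=\bigoplus_{i<0}\mf{g}_i,\qquad \mf{n}^\nu=\bigoplus_{i<0}t^i\mf{g}_i,\qquad N=\exp\mf{n},\qquad N^\nu=\exp(\mf{n}^\nu\otimes_{B^+}\mbb{B}^+). \]
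Then $Y^\circ=N^\nu/L^+N$ is open in $Y$: it is the preimage of the big cell of a flag variety under the Bia\l ynicki-Birula map. Its translates cover $Y$.

Choose a chain of graded lattices $\mf{n}^\nu=\mf{n}_0\supset\dots\supset\mf{n}_d=\mf{n}$ with quotients of length one, by shrinking first the summand of weight $-1$, then that of weight $-2$, and so on. Then $[\mf{n}_{j-1},\mf{n}_{j-1}]\subseteq\mf{n}_j$. If $Y_j=N^\nu/\exp(\mf{n}_j\otimes\mbb{B}^+)$, it follows that $Y_j\to Y_{j-1}$ is a torsor under $\mbb{G}_{a,C}^\diamond$. Here $Y_0$ is a point and $Y_d=Y^\circ$.

\subsubsection{}Let $\mbb{D}=\BC(\mc{O}(1))$. It is the diamond of the open unit disc over $C^\flat$. A trivialization of $\mc{O}(1)$ at $\infty$ gives a map $\mbb{D}\to\mbb{B}^+$, and the composite $\mbb{D}\to\mbb{G}_{a,C}^\diamond$ is an $\ul{E}$-torsor. Choose $v_j\in\mf{n}_{j-1}\setminus\mf{n}_j$. By a \emph{chart} we mean a translate of the map
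\[ \mbb{D}^d\to Y^\circ\subseteq Y,\qquad (a_1,\dots,a_d)\mapsto\exp(a_1v_1)\cdots\exp(a_dv_d). \]

\begin{lemma}\label{lem.chart}
Charts are partially proper and quasi-pro-\'etale, and their images cover $Y$. Let $D\to Y$ and $Q\to D\times_Y\mbb{D}^d$ be separated \'etale maps, with $Q$ quasi-compact. Then $Q\to D$ factors as $Q\to D'\to D$, where $D'\to D$ is separated \'etale and $Q\to D'$ is a composite of torsors under pro-$p$ groups.
\end{lemma}
\begin{proof}
The map $\mbb{D}^j\times_{Y_j}Y^\circ\to\mbb{D}^{j-1}\times_{Y_{j-1}}Y^\circ$ is a base change of $\mbb{D}^j\to\mbb{D}^{j-1}\times\mbb{G}_{a,C}^\diamond$. So $\mbb{D}^d\to Y^\circ$ is a composite of $\ul{E}$-torsors, which gives the first claim. An $\ul{E}$-torsor $T'\to T$ is the limit of the separated \'etale maps $T'/p^n\mc{O}_E\to T$, and a quasi-compact separated \'etale $Q\to T'$ descends to some level. Applying this $d$ times gives the second claim.
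\end{proof}

\section{Finiteness across the very special locus}\label{s.range}
In this section we prove Theorem \ref{thm.range}(2) (see Proposition \ref{prop.purity}).

\subsection{Setup}

\subsubsection{}Let $V\subseteq V^+$ be quasi-compact open subsets of $\M$, and choose an open pro-$p$ subgroup $K\subseteq G^\der(E)$ preserving both. Then $D=V^+/K$ is separated and \'etale over $Y$. Let $\mc{F}$ be the extension by zero to $D$ of the constant sheaf $\Lambda$ on $V/K$.

A decreasing basis of open normal subgroups of $K$ splits the pushforward of $\Lambda$ along $V^+\to D$ as a direct sum $\bigoplus_{n\geq0}\mc{L}_n$. Each $\mc{L}_n$ is a self-dual local system, and is a direct summand of the pushforward of $\Lambda$ from a finite \'etale cover.

By a \emph{test object} we mean a quasi-compact separated \'etale map $D'\to D$. For a test object put
\[ P^i(D')=\prod_nH^i(D',\mc{F}\otimes\mc{L}_n)\Big/\bigoplus_nH^i(D',\mc{F}\otimes\mc{L}_n). \]
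This vanishes exactly when $H^i(D',\mc{F}\otimes\mc{L}_n)=0$ for all large $n$.

\begin{lemma}\label{lem.off}
If a test object $D'$ does not meet the image of the very special locus, then $P^i(D')=0$ for all $i$.
\end{lemma}
\begin{proof}
Let $O\subseteq D'$ be the preimage of $V/K$, and let $p_1,p_2$ be the projections from $D'\times D'$. The set where $p_1^{-1}O$ and $p_2^{-1}O$ differ is constructible and misses the diagonal. The diagonal is the intersection of its quasi-compact open neighborhoods. So one of these, say $R$, satisfies $p_1^*\mc{F}|_R=p_2^*\mc{F}|_R$. We now restrict $p_1$ and $p_2$ to $R$.

By Proposition \ref{prop.smooth}, $D'\times_DV^+$ is cohomologically smooth. Hence so is the quasi-compact map $R\times_{p_2,D}V^+\to D'$ induced by $p_1$. It follows that
\[ \bigoplus_nRp_{1!}(\omega_{p_1}\otimes p_2^*\mc{L}_n) \]
is perfect-constructible, so its summands vanish for large $n$. For such $n$, Verdier duality gives
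\[ Rp_{1*}(p_1^*\mc{F}\otimes p_2^*\mc{L}_n)=R\mc{H}om\big(Rp_{1!}(\omega_{p_1}\otimes p_2^*\mc{L}_n),\mc{F}\big)=0. \]
Thus $R\Gamma(R,p_2^*(\mc{F}\otimes\mc{L}_n))=0$. The diagonal is a section of $p_2$, so $R\Gamma(D',\mc{F}\otimes\mc{L}_n)=0$.
\end{proof}

\subsection{A Hartogs lemma}

\subsubsection{}Let $g:Q\to W$ be a smooth map of affinoid rigid spaces over $C^\flat$, of pure relative dimension $k$. Let $h=(h_1,\dots,h_m)$ be a closed immersion of $Q$ into the closed unit polydisc over $W$, and put $\|h\|=\max|h_j|$. For $r<r'\leq1$ in the value group of $C^\flat$, consider the quasi-compact open subsets
\[ Q(r')=\{\|h\|\leq r'\},\qquad Q(r,r')=\{r\leq\|h\|\leq r'\}. \]

\begin{lemma}\label{lem.hartogs}
Let $\mc{L}$ be a direct summand of the pushforward of $\Lambda$ from a finite \'etale cover of $Q$, and let $\mc{F}'$ be a sheaf of $\Lambda$-modules on $W$. For $i<k$, the restriction map
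\[ H^i(Q(r'),g^*\mc{F}'\otimes\mc{L})\to H^i(Q(r,r'),g^*\mc{F}'\otimes\mc{L}) \]
is injective.
\end{lemma}
\begin{proof}
The open subset $Q^\circ=\bigcup_{s<r'}Q(s)$ is partially proper over $W$. It contains the closed subset $Q(r')\setminus Q(r,r')$, which is proper over $W$. So a class in the kernel comes from
\[ H^i\big(W,\mc{F}'\otimes Rg_!(\mc{L}|_{Q^\circ})\big). \]
It suffices to show that $R^jg_!(\mc{L}|_{Q^\circ})=0$ for $j<k$. This sheaf is overconvergent \cite[\S8.2]{Huber}, so we may check this at a rank one geometric point $w$. The stalk there is $\varinjlim_sH^j_c(Q(s)_w,\mc{L})$. By Poincar\'e duality, each term is dual to $H^{2k-j}(Q(s)_w,\mc{L}^\vee)$. This vanishes for $j<k$, because an affinoid of dimension $k$ over an algebraically closed field has no cohomology with coefficients in $\Lambda$ above degree $k$ (\cite[Theorem 7.3]{BM} and \cite[\S3.2]{Huber}).
\end{proof}

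\subsection{The support of the first obstruction}

\begin{proposition}\label{prop.purity}
For every test object $D'$ and every $i<d-e(V)$, we have $P^i(D')=0$.
\end{proposition}
\begin{proof}
Let $i$ be minimal such that $P^i(D')\neq0$ for some test object $D'$, and fix $0\neq s\in P^i(D')$. We must show that $i\geq d-e(V)$.

\emph{Step 1: the support of $s$.} Forming $\prod_n/\bigoplus_n$ is exact, so a cover of one test object by another gives a \v{C}ech spectral sequence for $P^*$. By minimality of $i$, restriction along such a cover is injective on $P^i$. Let $\Sigma\subseteq|D'|$ be the closed set of points that have no \'etale neighborhood on which $s$ vanishes. By this injectivity, $s$ vanishes on every quasi-compact open subset disjoint from $\Sigma$. In particular $\Sigma\neq\emptyset$.

Let $\Sigma'$ be the set of points with the same rank one generalization as some point of $\Sigma$. It is stable under generalization. It is also closed, being the preimage of a compact subset of the maximal Hausdorff quotient of $|D'|$. By Lemma \ref{lem.off}, $\Sigma$ lies over the image of the very special locus. It also lies over the closure of $V/K$, which consists of specializations of points of $V/K$. Hence $\trdeg\leq e(V)$ on the rank one points of $\Sigma'$.

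Choose a chart whose image meets the image of $\Sigma$. Then $T=D'\times_Y\mbb{D}^d$ is a rigid space over $C^\flat$ with \'etale coordinates $y_1,\dots,y_d$. Let $\Sigma_T\subseteq\Sigma'_T$ be the preimages of $\Sigma\subseteq\Sigma'$. Choose a rank one point $x\in\Sigma'_T$ with $e:=\trdeg(x)$ maximal. Then $e\leq e(V)$. As charts are partially proper, $x$ specializes to a point $x^+\in\Sigma_T$. We assume that $i<d-e$ and derive a contradiction.

\emph{Step 2: a fibration.} Choose functions $g_1,\dots,g_e$ near $x^+$ whose values at $x$ have absolute value one and reduce to a transcendence basis of the residue field. Replacing each $g_j$ by $g_j+cy_j$, with $c\in C^\flat$ small, preserves this property. The determinant $\det(\partial(g_j+cy_j)/\partial y_{j'})_{j,j'\leq e}$ is a monic polynomial in $c$, so we can arrange that it does not vanish at $x$, nor therefore at $x^+$. We obtain an affinoid neighborhood $Q$ of $x^+$ and a smooth map $g:Q\to W$ to a polydisc, of relative dimension $d-e$. Put $w=g(x)$ and $w^+=g(x^+)$. By maximality of $e$, every rank one point of $\Sigma'_T\cap Q$ above $w$ has residue field algebraic over that of $w$.

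In particular this holds for $x$, so $g$ maps the generalizations of $x^+$ bijectively to those of $w^+$. Let $O\subseteq Q$ be the preimage of $V/K$. There is then a quasi-compact open $O'\subseteq W$ such that $O$ and $g^{-1}O'$ contain the same generalizations of $x^+$. These two constructible sets agree near $x^+$. After shrinking $Q$, we therefore have $\mc{F}|_Q=g^*\mc{F}'$ for a sheaf $\mc{F}'$ on $W$.

\emph{Step 3: an empty shell.} Let $\Spa(C',C'^+)\to W$ be the strict localization at $w^+$, and lift $x^+$ to $Q\times_W\Spa(C',C'^+)$. From now on we freely replace $W$ by an affinoid \'etale neighborhood of this geometric point, and $Q$ by its base change. Choose a closed immersion $h$ of $Q$ into a unit polydisc over $W$.

Consider the rank one points of $\Sigma'_T$ in $Q\times_W\Spa(C',\mc{O}_{C'})$. They form a compact subset of the associated Berkovich space. By Step 2 they all have the same residue field as $C'$. So each of them lies in one of the open residue polydiscs $\{\|h-a\|<1\}$, with $a\in\mc{O}_{C'}^m$. The one containing $x$ has a center in $(C'^+)^m$. After shrinking $W$ and translating $h$ by a section of $(\mc{O}_W^+)^m$, we may assume that this center is $0$.

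Distinct residue polydiscs are disjoint and open, so our compact set meets $\{\|h\|<1\}$ in a compact set. Hence there are $r<r'<1$ such that $\|h\|<r$ on this intersection. Then $x^+\in Q(r')$. As $\Sigma'_T$ is stable under generalization, it misses $Q(r,r')\times_W\Spa(C',C'^+)$. As it is closed, it misses $Q(r,r')$ after shrinking $W$ once more.

\emph{Step 4: conclusion.} The image of $Q(r,r')$ in $D'$ lies in a quasi-compact open subset disjoint from $\Sigma$, so $s$ pulls back to zero on $Q(r,r')$. By Lemma \ref{lem.hartogs}, applied to each $\mc{L}_n$, it pulls back to zero on $Q(r')$. By Lemma \ref{lem.chart}, it then vanishes on an \'etale neighborhood of the image of $x^+$ in $D'$. This contradicts $x^+\in\Sigma_T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.range}(2)]
We have
\[ H^i(V)=\bigoplus_nH^i(V/K,\mc{L}_n),\qquad H^i_c(V)=\bigoplus_nH^i_c(V/K,\mc{L}_n). \]
Each summand is finite dimensional, since $V/K$ is quasi-compact and cohomologically smooth. Let $i<d-e(V)$. Proposition \ref{prop.purity} with $V^+=V$ shows that $H^i(V)$ is finite dimensional. Since $\M$ is partially proper, we can also take $V^+$ to contain the closure of $V$. Then $H^i(D,\mc{F}\otimes\mc{L}_n)=H^i_c(V/K,\mc{L}_n)$, so $H^i_c(V)$ is finite dimensional. Finally, $H^i(V/K,\mc{L}_n)$ is dual to $H_c^{2d-i}(V/K,\mc{L}_n)$ for every $i$. So $H^i(V)$ is finite dimensional if and only if $H^{2d-i}_c(V)$ is. This gives the degrees above $d+e(V)$.
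\end{proof}

\section{Analysis at a very special point}\label{s.analysis}
In this section we prove Theorem \ref{thm.sharp}. The main step is Proposition \ref{prop.infinite}.

\subsection{Setup}

\subsubsection{}\label{sss.e}
For a geometric point $z$ and $0\neq\xi\in\mf{s}_z$, put
\[ \mc{T}_\xi=\{v\in\Emax:[\xi,v]\in\mf{g}_z\},\qquad e(z,\xi)=\deg\mc{T}_\xi^{>0}. \]

\begin{proposition}\label{prop.infinite}
Let $z\in\M(C)$ and $0\neq\xi\in\mf{s}_z$. Assume that either
\begin{itemize}
\item[(S)] $\xi$ is semisimple, or
\item[(N)] $\xi$ is nilpotent, $b$ is basic and $[\mu]$ is minuscule.
\end{itemize}
Then $H^{d-e(z,\xi)}(V)$ is infinite dimensional for every sufficiently small quasi-compact open neighborhood $V$ of $z$.
\end{proposition}

We fix such a pair $(z,\xi)$ until the end of \S\ref{ss.specialization}. In each case we choose the cocharacter $\nu$ of \S\ref{sss.coordinates}, a connected subgroup $H\subseteq G$ with Lie algebra $\mf{h}$, and a Banach--Colmez space $A$. We put $\mf{n}_H=\mf{n}\cap(\mf{h}\otimes B^+)$ and $\mf{n}_H^\nu=\mf{n}^\nu\cap(\mf{h}\otimes B)$.

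\subsubsection{}\label{sss.S}
In case (S), the centralizer $L$ of $\xi$ is connected and reductive, and $\mf{g}=\mf{l}\oplus\mf{m}$ with $\mf{m}=[\xi,\mf{g}]$. Write $\pi_\HT(z)=gL^+G$. Then $\Ad(g^{-1})\xi\in\mf{g}^+$ is a $B^+$-point of the closed orbit $G/L$. It lifts to $G(B^+)$, so $g\in L(B)G(B^+)$. We may therefore choose $\nu$ with values in $L_{B^+}$. Then $\mf{g}_z=\mf{l}_z\oplus\mf{m}_z$. We put
\[ H=L^\der,\qquad A=\BC(\mf{m}_z^{>0}). \]
The sections of $A$ are nilpotent, because they raise the Harder--Narasimhan filtration of $\mf{g}_z$. Since $\ad\xi$ is an automorphism of $\mf{m}_z$, we have $\mc{T}_\xi=(\mf{l}\otimes\mc{O}_X+\mf{l}_z)\oplus\mf{m}_z$.

\subsubsection{}In case (N), choose a coefficient field $k\subseteq B^+$ containing $E$. As $G(B^+)$ acts on a minuscule Schubert cell through $G(C)$, we may choose $\nu$ over $k$. The weight $1$ component of $\xi$ is defined over $k$ and divisible by $t$, so it is zero. We put
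\[ H=Z_G(\xi)^\circ,\qquad A=0. \]
By the Jacobson--Morozov theorem, $\xi\in[\xi,\mf{g}]=\mf{h}^\perp$. The bundle $\mf{g}_z$ is trivial and contained in $\mc{T}_\xi$, so $e(z,\xi)$ is the dimension of the kernel of $\ad\xi$ on $\Emax/\mf{g}_z$. By duality, this is also the rank of its kernel $\mf{n}_H$ on $\mf{n}$.

\subsubsection{}\label{sss.common}
The following now hold in both cases. The group $H$ fixes $\xi$, we have $\mf{h}\subseteq\xi^\perp$ and $\mf{n}\subseteq\xi^\perp\otimes B^+$, and $\mf{n}_H$ is a graded submodule of $\mf{n}$. The space $\mf{v}=\xi^\perp/\mf{h}$ carries the alternating form $\omega(v,v')=\langle\xi,[v,v']\rangle$. The module $\overline{\mf{n}}=\mf{n}/\mf{n}_H$ is an isotropic direct summand of $\mf{v}\otimes B^+$.

Put $\overline{\mf{n}}^\nu=\mf{n}^\nu/\mf{n}_H^\nu$, and let $\mc{V}\supseteq\mf{v}\otimes\mc{O}_X$ be the modification with lattice $\mf{v}\otimes B^++\overline{\mf{n}}^\nu$. Its slopes are non-negative, and $A\subseteq\mbb{V}:=\BC(\mc{V})$. Put $\delta=\dim A$ and $i_0=d-e(z,\xi)$. In both cases $e(z,\xi)=\mr{length}(\mf{n}^\nu_H/\mf{n}_H)+\delta$, so
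\[ \deg\mc{V}=i_0+\delta. \]

\subsection{Construction of a degeneration}

\subsubsection{}We use dilatations of group schemes \cite[\S3]{MRR} over $\mbb{A}^1=\Spec E[\epsilon]$. The dilatation $\mc{G}'$ of $G\times\mbb{A}^1$ along $H\times\{0\}$ has special fiber $(\mf{g}/\mf{h})\rtimes H$. Let $\mc{G}$ be the dilatation of $\mc{G}'$ along the subgroup $\mf{v}\rtimes H$ of that fiber. It is smooth and affine with connected fibers, the map $\mc{G}\to G\times\mbb{A}^1$ is an isomorphism where $\epsilon\neq0$, and
\[ \Lie\mc{G}=\mf{h}[\epsilon]+\epsilon\,\xi^\perp[\epsilon]+\epsilon^2\mf{g}[\epsilon]. \]
The special fiber is $J\rtimes H$, where $J$ is the unipotent group with Lie algebra $\mf{v}\oplus\mf{g}/\xi^\perp$. In exponential coordinates,
\[ J=\mf{v}\times\mbb{G}_a,\qquad (v,c)(v',c')=(v+v',\,c+c'+\tfrac12\omega(v,v')). \]

Since $\overline{\mf{n}}$ is a direct summand and we are in characteristic zero, the scheme-theoretic intersection $N\cap H$ is $\exp\mf{n}_H$. So the dilatation $\mc{N}$ of $N\times\mbb{A}^1$ along $\exp\mf{n}_H$ is a closed subgroup of $\mc{G}'_{B^+}$. Its special fiber lies in $\mf{v}\rtimes H$, so it is also a closed subgroup of $\mc{G}_{B^+}$. Its Lie algebra is $\mf{n}_H[\epsilon]+\epsilon\mf{n}[\epsilon]$, and it meets $J$ in $\overline{\mf{n}}\times\{0\}$.

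\subsubsection{}Let $S=\{0\}\cup\{p^m:m\geq0\}\subseteq E$. Over $\ul{S}$, the rings $\mbb{B}_e$ and $\mbb{B}^+$ are $E[\epsilon]$-algebras, where $\epsilon$ is the inclusion $S\to E$. Define $v$-sheaves over $\ul{S}$ by
\begin{gather*}
\mc{N}^\nu=\exp\big((\mf{n}^\nu_H[\epsilon]+\epsilon\mf{n}^\nu[\epsilon])\otimes_{B^+[\epsilon]}\mbb{B}^+\big),\qquad
\widetilde{Y}=\mc{N}^\nu/\mc{N}(\mbb{B}^+)\subseteq\mc{G}(\mbb{B})/\mc{G}(\mbb{B}^+),\\
\widetilde{\M}=\{u\in\mc{G}(\mbb{B}_e):u\,\mc{G}(\mbb{B}^+)\in\widetilde{Y}\}.
\end{gather*}
As in \S\ref{sss.coordinates}, $\widetilde{Y}\to\ul{S}$ is a composite of $\mbb{G}_{a,C}^\diamond$-torsors. So $\widetilde{Y}$ is a locally spatial diamond, partially proper and cohomologically smooth over $\ul{S}$. The map $\mc{G}\to G$ induces $\pi:\widetilde{\M}\to\M$. For $\epsilon\neq0$ it identifies the fiber $\widetilde{\M}_\epsilon$ with the open subset $\pi_\Hdg^{-1}(Y^\circ)$.

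Let $\Gamma\to S$ be the family of $p$-adic Lie groups $\mc{G}_\epsilon(E)$. Since $\mc{G}$ is smooth, a continuous section passes through every point of $\Gamma$.

\begin{lemma}\label{lem.torsor}
The map $\widetilde{\M}\to\widetilde{Y}$ is a $\ul{\Gamma}$-torsor over an open subset. In particular, $\widetilde{\M}$ is a locally spatial diamond. It is partially proper.
\end{lemma}
\begin{proof}
The fiber over the class of $n\in\mc{G}(\mbb{B})$ is $\{u\in\mc{G}(\mbb{B}_e):u^{-1}n\in\mc{G}(\mbb{B}^+)\}$. Since $\mbb{B}_e\cap\mbb{B}^+=\ul{E}$, it is a pseudo-torsor under $\ul{\Gamma}$. Suppose $n$ is defined over an affinoid perfectoid $T$, and that the fiber is non-empty at a geometric point $y$ of $T$. We must find sections $v$-locally on a neighborhood of $y$.

There is a closed embedding $\mc{G}\subseteq\GL_m$ over $\mbb{A}^1$ such that $\mc{Q}=\GL_m/\mc{G}$ is smooth and quasi-affine; this follows from \cite[Corollary 11.7]{PZ}, applied over $\mbb{A}^2$. The locus where a vector bundle on the relative curve is trivial is open, and over it the bundle is pro-\'etale locally trivial \cite[Theorem III.2.4]{FS}. So after replacing $T$ by a pro-\'etale cover of a neighborhood of $y$, we can write $n=gk$ with $g\in\GL_m(\mbb{B}_e)$ and $k\in\GL_m(\mbb{B}^+)$.

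The images of $g^{-1}$ and $k$ in $\mc{Q}(\mbb{B})$ agree. As $\mc{Q}$ is quasi-affine, they come from a continuous map $\sigma:|T|\to\mc{Q}(E)$. An element $u$ lies in the fiber exactly when $g^{-1}u$ is a section of $\ul{\GL_m(E)}$ lifting $\sigma$. The map $\GL_m(E)\times E\to\mc{Q}(E)$ is a submersion of $p$-adic manifolds, so it has open image and local sections. This proves the first claim. Finally, $\widetilde{\M}$ is separated and its $(R,R^+)$-points do not depend on $R^+$.
\end{proof}

\begin{lemma}\label{lem.action}
Let $\mc{U}\subseteq\widetilde{\M}$ and $A'\subseteq A$ be quasi-compact open subsets. Over a neighborhood of $0$ in $S$, the formula $(a,u)\mapsto\exp(\epsilon a)u$ defines a map $A'\times\mc{U}\to\widetilde{\M}$. At $\epsilon=0$ it is left multiplication by $(a,0)\in J(\mbb{B}_e)$.
\end{lemma}
\begin{proof}
We may assume we are in case (S). Since $a$ is nilpotent and orthogonal to $\xi$, the universal property of dilatations lifts $\exp(\epsilon a)$ to $\mc{G}(\mbb{B}_e)$, with value $(a,0)$ at $\epsilon=0$.

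Conjugation by $\nu$ preserves $H$ and $\xi$, so it extends to $\mc{G}_{B^+}$. Write $\theta$ for conjugation by $\nu(t)$. Let $\mc{P}\subseteq\mc{G}_{B^+}$ be the attracting subgroup, so that $\theta\mc{P}(\mbb{B}^+)\subseteq\mc{G}(\mbb{B}^+)$. The strictly repelling subgroup is $\mc{N}$, since both are smooth closed subgroups and they agree where $\epsilon\neq0$. So multiplication $\mc{N}\times\mc{P}\to\mc{G}_{B^+}$ is an open immersion \cite[Proposition 2.1.8]{CGP}. Its image contains $J$, and hence contains $\mc{N}_0J=J\mc{N}_0$.

We have $\exp(\epsilon a)=\theta(a')$ with $a'\in\mc{G}(\mbb{B}^+)$. Locally $u=\theta(n)k$ with $n\in\mc{N}(\mbb{B}^+)$ and $k\in\mc{G}(\mbb{B}^+)$. Thus $\exp(\epsilon a)u=\theta(a'n)k$ lies in $\widetilde{\M}$ as soon as $a'n\in\mc{N}\mc{P}$. This is an open condition which holds at $\epsilon=0$, and we conclude by quasi-compactness.
\end{proof}

\subsection{Computation on the special fiber}

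\subsubsection{}Let $M\subseteq\widetilde{\M}_0$ be the fiber of $\pi$ over $z=1$. It consists of the elements of $J(\mbb{B}_e)$ that can locally be written $(n,0)(v^+,c^+)$, with $n\in\overline{\mf{n}}^\nu\otimes\mbb{B}^+$ and $(v^+,c^+)\in J(\mbb{B}^+)$. For a section $v=n+v^+$ of $\mc{V}$ near $\infty$, put $q(v)=\frac12\omega(n,v^+)\in\mbb{B}/\mbb{B}^+$. Since $\overline{\mf{n}}$ is isotropic, this does not depend on the decomposition. We find
\[ M=\{(v,c)\in\mbb{V}\times\mbb{B}_e: c\equiv q(v)\bmod\mbb{B}^+\}, \]
which is an $\ul{E}$-torsor $f:M\to\mbb{V}$. The polarization of the quadratic form $q$ is
\[ q(v+v')-q(v)-q(v')=\omega(n,v')-\tfrac12\omega(v,v')=:q(v,v'). \]
A geometric point $v\in\mbb{V}(C')$ defines an extension of $\mc{V}$ by $\mc{O}$ on $X_{C'}$, namely
\[ \mc{V}_v=\{(v',c)\in\mc{V}\oplus\mc{O}(*\infty):c\equiv q(v,v')\}. \]

\begin{lemma}\label{lem.kernel}
There is a finite dimensional $E$-subspace $F\subseteq\mbb{V}(C)$ with $F\cap A(C)=0$ such that, for every $C'$, the extension $\mc{V}_v$ is non-split unless $v\in A(C')+F$.
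\end{lemma}
\begin{proof}
We work over $C'$. Suppose $\mc{V}_v$ splits, and write $v=n+v^+$. Then $q(v,-)$ lifts to a map $\mc{V}\to\mc{O}(*\infty)$, and so $\omega(n,-)=\langle[\xi,n],-\rangle$ does too. That is, there is an $\eta\in\mf{g}\otimes B_e$ such that $\eta-[\xi,n]$ pairs integrally with $\xi^\perp\otimes B^++\mf{n}^\nu$. This module is the kernel of $\langle\xi,-\rangle$ on $\mf{g}^++\mf{g}_z^+$, so
\[ \eta-[\xi,n]\in(\mf{g}^+\cap\mf{g}_z^+)+B\xi. \]
We have $B=B_e+B^+$ and $\xi\in\mf{g}^+\cap\mf{g}_z^+$. After changing $\eta$ by an element of $B_e\xi$, we may thus drop the term $B\xi$.

Now $[\xi,n]\in\mf{g}_z^+$, so $\eta\in H^0(\mf{g}_z)$. Also $\eta-[\xi,v]$ lies in $\mf{g}^+\cap(\mf{g}\otimes B_e)=\mf{g}$. Hence
\[ [\xi,v]\in H^0(\mf{g}_z)+\mf{g}. \]
In case (N) the right side is finite dimensional and independent of $C'$, and $\ad\xi$ is injective on $\mf{v}$. In case (S), $\mc{V}$ is the direct sum of $\mf{m}\otimes\mc{O}+\mf{m}_z$ and a trivial bundle killed by $\ad\xi$, so $v\in H^0(\mf{m}_z)+\mf{v}$. In both cases $v$ lies in the sum of $A(C')$ and a fixed finite dimensional subspace of $\mbb{V}(C)$.
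\end{proof}

\subsubsection{}We recall two facts on Banach--Colmez spaces. First, suppose $\mc{A}$ has positive slopes. Then the compactly supported cohomology of $\BC(\mc{A})$, over any base, is $\Lambda[-2\deg\mc{A}]$, and translations act trivially on it \cite[Proposition II.3.5 and the proof of Proposition V.2.1]{FS}. Second, an injective map of Banach--Colmez spaces is a closed immersion, because its cokernel is again a Banach--Colmez space \cite{LeBras} and so is separated.

Choose finitely many closed points of $X\setminus\infty$ such that evaluation at them is injective on $\mbb{V}$. For a function on $X\setminus\infty$ with values in an $E$-vector space with a fixed basis, let $\|\cdot\|$ be the maximum of the absolute values of its coordinates at these points. For $r\in p^{\mbb{Z}}$, the subgroups $\mbb{V}(r)$ and $A(r)$ defined by $\|\cdot\|\leq r$ are quasi-compact and open. They form bases of neighborhoods of $0$.

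For an open immersion $j:O\to T$, write $H^i(T;O)=H^i(T,j_!\Lambda)$. If $r<R$, the closure of $A(r)$ is proper and lies in $A(R)$. So for an open $O\subseteq A(r)\times T$, the trace of $A$ gives
\[ \int_{A(R)}:H^{i+2\delta}(A(R)\times T;O)\to H^i(T), \]
and likewise with coefficients in a local system on $T$. This map commutes with pullback in $T$, and it is unchanged if $R$ is decreased while remaining larger than $r$.

\begin{lemma}\label{lem.gauss}
There are a compact open subgroup $E_0\subseteq E$, an $E_0$-stable quasi-compact open $U\subseteq M$, and a class $\beta\in H^{i_0+2\delta}(M;U)$ with the following property. For large $R$, with $m:A(R)\times U\to M$ the map of Lemma \ref{lem.action}, the class $\int_{A(R)}m^*\beta\in H^{i_0}(U)$ is not fixed by $E_0$.
\end{lemma}
\begin{proof}
Let $\psi:E\to\Lambda^\times$ be a non-trivial smooth character, and let $\mc{L}$ be the rank one local system on $\mbb{V}$ attached to $M$ and $\psi$. The map $m$ commutes with $E$ and lifts translation by $A$. So it identifies the pullback of $\mc{L}$ under addition $A\times\mbb{V}\to\mbb{V}$ with its pullback under the projection.

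We compute $H^*_c(\mbb{V}^2,\mc{L}\boxtimes\mc{L}^{-1})$ using the difference map $\mbb{V}^2\to\mbb{V}$. The fiber over a geometric point $v$ is $\{(v+v',v')\}\cong\mbb{V}$. On it, $\mc{L}\boxtimes\mc{L}^{-1}$ is attached to $\psi$ and the torsor $\BC(\mc{V}_v)\to\mbb{V}$. If $\mc{V}_v$ splits, this local system is trivial, and its compactly supported cohomology lies in degree $2\deg\mc{V}$. If not, then $\mc{O}$ maps to zero in the trivial bundle $\mc{V}_v/\mc{V}_v^{>0}$. Then $E\subseteq\BC(\mc{V}_v^{>0})$ acts trivially on $H^*_c(\BC(\mc{V}_v))$. The compactly supported cohomology of the fiber is the space of $\psi$-coinvariants of this, so it vanishes.

By Lemma \ref{lem.kernel}, we may therefore restrict to the preimage of the closed subset $A\times\ul{F}\subseteq\mbb{V}$. Pushing forward to $\ul{F}$ shows two things. First, $H^*_c(\mbb{V}^2,\mc{L}\boxtimes\mc{L}^{-1})$ is concentrated in degree $2\delta+2\deg\mc{V}=2(i_0+2\delta)$. Second, restriction to the fiber over $0\in F$ is a surjection
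\[ H^*_c(\mbb{V},\mc{L})\otimes H^*_c(\mbb{V},\mc{L}^{-1})=H^*_c(\mbb{V}^2,\mc{L}\boxtimes\mc{L}^{-1})\to H^*_c(A\times\mbb{V})\neq0. \]
So each of $H_c^*(\mbb{V},\mc{L}^{\pm1})$ is non-zero in exactly one degree. Writing $-1$ as a sum of four squares in $E$ gives a matrix $Q\in\GL_4(E)$ with $Q^tQ=-1$, as in Zarhin's trick. It defines an automorphism of $\mbb{V}^4$ carrying $\mc{L}^{\boxtimes4}$ to its inverse. The two degrees are thus equal, so both are $i_0+2\delta$.

Choose $\beta'\in H^{i_0+2\delta}_c(\mbb{V},\mc{L})$ and $\alpha\in H^{i_0+2\delta}_c(\mbb{V},\mc{L}^{-1})$ whose product has non-zero image under this surjection. Choose $r$ such that both come from $\mbb{V}(r)$, and let $R>r$. Pulling back $\beta'$ under addition and applying $\int_{A(R)}$ gives $\overline{\beta}'\in H^{i_0}(\mbb{V}(r),\mc{L})$. By the projection formula, the image of $\beta'\otimes\alpha$ in $H_c^*(A\times\mbb{V})\cong H_c^{*-2\delta}(\mbb{V})$ is the image of $\overline{\beta}'\cup\alpha$. Hence $\overline{\beta}'\neq0$.

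For large $R'$, the subset $M'=\{\|v\|\leq R,\ \|c\|\leq R'\}$ of $M$ is a torsor over $\mbb{V}(R)$ under $E_0=\{c\in E:|c|\leq R'\}$. It is open and closed in $f^{-1}\mbb{V}(R)$ and is preserved by $A(R)$, and $\psi|_{E_0}\neq1$. On $\mbb{V}(R)$, the sheaf $\mc{L}$ is the direct summand of $(f|_{M'})_*\Lambda$ for a non-trivial character of $E_0$. Put $U=M'\cap f^{-1}\mbb{V}(r)$. Then $\beta'$ defines a class $\beta\in H^{i_0+2\delta}(M';U)=H^{i_0+2\delta}(M;U)$. The class $\int_{A(R)}m^*\beta$ is the image of $\overline{\beta}'$, so it is a non-zero eigenvector for a non-trivial character of $E_0$.
\end{proof}

\subsection{Specialization}\label{ss.specialization}

\begin{lemma}\label{lem.specialize}
Let $\mc{U}\subseteq\widetilde{\M}$ be a quasi-compact open subset. If a class in $H^i(\mc{U})$ is non-zero on $\mc{U}_0$, then it is non-zero on $\mc{U}_\epsilon$ for all small $\epsilon$.
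\end{lemma}
\begin{proof}
An embedding $\mc{G}\subseteq\GL_m$ defines compact open families of pro-$p$ congruence subgroups $\Gamma_k\subseteq\Gamma$. For large $k$, the set $\mc{U}$ is stable under $\Gamma_k$ and the class comes from $\mc{U}/\Gamma_k$. The map $\Gamma/\Gamma_k\to S$ is a separated local homeomorphism. So by Lemma \ref{lem.torsor}, $\mc{U}/\Gamma_k$ is \'etale over $\widetilde{Y}$. Thus $g:\mc{U}/\Gamma_k\to\ul{S}$ is quasi-compact and cohomologically smooth. A perfect-constructible complex on a profinite set is locally constant, so $Rg_*\Lambda=(Rg_!\omega_g)^\vee$ is locally constant. The class is therefore non-zero on $(\mc{U}/\Gamma_k)_\epsilon$ for small $\epsilon$, and pullback to $\mc{U}_\epsilon$ is injective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.infinite}]
Take $E_0$, $U$ and $\beta$ as in Lemma \ref{lem.gauss}. We shrink $S$ around $0$ whenever necessary. In case (N) we have $A=0$, Step 2 is vacuous, and the integrals below simply forget supports.

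\emph{Step 1: spreading out $\beta$.} Choose a quasi-compact open $\mc{U}\subseteq\widetilde{\M}$ with $\mc{U}\cap M=U$. By partial properness, its closure lies in a quasi-compact open $\mc{U}^+$. For an open $O\subseteq\widetilde{\M}$, excision gives
\[ H^*(O;O\cap\mc{U})=H^*(O\cap\mc{U}^+;O\cap\mc{U}). \]
Now $M\cap\mc{U}^+$ is the limit of the spatial diamonds $\pi^{-1}(V_1)\cap\mc{U}^+$, as $S$ shrinks to $0$ and $V_1$ runs over the quasi-compact open neighborhoods of $z$. So for some $V_1\subseteq\pi_\Hdg^{-1}(Y^\circ)$, after replacing $\mc{U}$ by $\mc{U}\cap\pi^{-1}(V_1)$, the class $\beta$ extends to
\[ \beta\in H^{i_0+2\delta}(\pi^{-1}(V_1);\mc{U}). \]
For $\epsilon\neq0$ it restricts to $\beta_\epsilon\in H^{i_0+2\delta}(V_1;\mc{U}_\epsilon)$. The set $V_1$ does not depend on $\epsilon$.

\emph{Step 2: an estimate.} As $H$ fixes $\xi$, the function $\Phi(u)=(\Ad(u)\xi-\xi)/\epsilon$ is regular on $\mc{G}$. So $\|\Phi\|$ is bounded on quasi-compact subsets of $\widetilde{\M}$. We have
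\[ \Phi(\exp(\epsilon a)u)=\exp(\epsilon\ad a)\Phi(u)+[a,\xi]+\tfrac{\epsilon}{2}[a,[a,\xi]]+\cdots, \]
where the sums are finite, and $\ad\xi$ is invertible on $\mf{m}$. Hence there are constants $r_0$ and $\kappa$ such that
\[ \|a\|\leq\kappa\max\big(\|\Phi(u)\|,\|\Phi(\exp(\epsilon a)u)\|\big)\quad\textrm{whenever }\|\epsilon a\|\leq r_0. \tag{$*$} \]

\emph{Step 3: averaging on $\M$.} For $a\in A$, the element $\exp(a)$ is an automorphism of $\mc{E}_b$, so $m(a,u)=\exp(a)u$ defines a map $A\times\M\to\M$. After decreasing $r_0$, every small enough quasi-compact open neighborhood $V$ of $z$ satisfies
\[ m(A(r_0)\times V)\subseteq V_1\quad\textrm{and}\quad \kappa\|\Ad(u)\xi-\xi\|\leq r_0/p\ \textrm{ for }u\in V. \]
Fix any such $V$. For small $\epsilon\neq0$ the last inequality also holds on $\mc{U}_\epsilon$, because $\|\Phi\|$ is bounded on $\mc{U}$. By $(*)$ with parameter $1$, the preimage of $\mc{U}_\epsilon$ in $A(r_0)\times V$ then lies in $A(r_0/p)\times V$. So we can define
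\[ \overline{\beta}_\epsilon=\int_{A(r_0)}m^*\beta_\epsilon\in H^{i_0}(V). \]

\emph{Step 4: averaging in the family.} Put $\mc{U}'=\mc{U}\cap\pi^{-1}(V)$, which contains $U$. Take $R$ such that $\kappa\|\Phi\|\leq R/p$ on $\mc{U}$. After shrinking $S$, Lemma \ref{lem.action} gives a map
\[ \widetilde{m}:A(R)\times\mc{U}'\to\pi^{-1}(V_1),\qquad (a,u)\mapsto\exp(\epsilon a)u. \]
By $(*)$, the preimage of $\mc{U}$ lies in $A(R/p)\times\mc{U}'$. So we can define
\[ \overline{\beta}=\int_{A(R)}\widetilde{m}^*\beta\in H^{i_0}(\mc{U}'). \]
Its restriction to $U$ is the class of Lemma \ref{lem.gauss}. For $\epsilon\neq0$, $(*)$ also shows that the preimage of $\mc{U}_\epsilon$ under $m:A(r_0)\times\mc{U}'_\epsilon\to V_1$ lies in $\epsilon A(R/p)\times\mc{U}'_\epsilon$. Multiplication by $\epsilon$ is an automorphism of $A$, so it changes the trace by a non-zero scalar. Therefore $\overline{\beta}$ and $\overline{\beta}_\epsilon$ agree on $\mc{U}'_\epsilon$ up to a non-zero scalar.

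\emph{Step 5: conclusion.} Choose $c\in E_0$ that does not fix $\overline{\beta}|_U$, and extend $(0,c)\in J(E)$ to a continuous section $\gamma$ of $\Gamma$. Since $J$ maps trivially to $G$, the elements $\gamma_\epsilon\in G(E)$ tend to $1$. In particular they preserve $V$ for small $\epsilon$. The class $\gamma^*\overline{\beta}-\overline{\beta}$ is defined on $\mc{U}'\cap\mc{U}'\gamma^{-1}$ and is non-zero on $U$. By Lemma \ref{lem.specialize} and Step 4,
\[ \gamma_\epsilon^*\overline{\beta}_\epsilon\neq\overline{\beta}_\epsilon\quad\textrm{in }H^{i_0}(V)\textrm{ for all small }\epsilon\neq0. \]
So no open subgroup of $G(E)$ acts trivially on $H^{i_0}(V)$. But each class in $H^{i_0}(V)$ comes from finite level, so it is fixed by an open subgroup. Hence $H^{i_0}(V)$ is infinite dimensional.
\end{proof}

\subsection{The dimension of the very special locus}\label{ss.dimension}
It remains to compare the numbers $e(z,\xi)$ with $e(V)$.

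\begin{lemma}\label{lem.semicontinuous}
The function $e(z,\xi)$ is upper semicontinuous on the closed subset $I\subseteq|\M|\times\mbb{P}(\mf{g})(E)$ of pairs with $\xi\in\mf{s}_z$.
\end{lemma}
\begin{proof}
Locally on $I$, choose a continuous representative for $\xi$. On the relative curve we then have a surjection of vector bundles
\[ \Emax\oplus(\mf{g}\otimes\mc{O})\oplus\mf{g}_z\to\Emax,\qquad (v,v_1,v_2)\mapsto[\xi,v]-v_1-v_2. \]
Its kernel $\mc{W}$ is a vector bundle. At a geometric point, $\mc{T}_\xi$ is the kernel of the projection $\mc{W}\to\mf{g}\otimes\mc{O}$, so $\mc{T}_\xi^{>0}=\mc{W}^{>0}$. The claim follows from semicontinuity of the Harder--Narasimhan polygon \cite[Theorem II.2.19]{FS}.
\end{proof}

\begin{lemma}\label{lem.trdeg}
Let $z\in\M(C')$ be a geometric point and let $0\neq\xi\in\mf{s}_z$. If $\xi$ is semisimple, or if $b$ is basic and $[\mu]$ is minuscule, then $\trdeg(z)\leq e(z,\xi)$.
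\end{lemma}
\begin{proof}
The function $\trdeg$ is preserved by quasi-pro-\'etale maps and can only drop under arbitrary maps. Suppose $b$ is basic and $[\mu]$ is minuscule. Then $\pi_\HT$ is a quasi-pro-\'etale map to a flag variety, and $\pi_\HT(z)$ lies in the zero scheme of the vector field $\xi$. This scheme is defined over $C$. Its tangent space at $\pi_\HT(z)$ is the kernel of $\ad\xi$ on $\Emax/\mf{g}_z$, of dimension $e(z,\xi)$. The bound follows.

Suppose $\xi$ is semisimple, and use the notation of \S\ref{sss.S}. Since $\pi_\HT(z)$ lies in the affine Grassmannian of $L$, we have $z=g\cdot z_L$. Here $z_L$ comes from a moduli space $\M_L$ of modifications of $L$-bundles of fixed type, which is defined over $C$, and $g$ is an automorphism of $\mc{E}_b$ over $C'$. By induction along the Harder--Narasimhan filtration, $g=j\exp(a)\exp(l)$, with $j\in G_b(E)$ and with $a$ and $l$ sections of $\mf{m}_z^{>0}$ and $\mf{l}_z^{>0}$. The element $\exp(l)$ preserves $\M_L$. So $j^{-1}z$ lies in the image of $A\times\M_L$, whose dimension is
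\[ \deg\mf{m}_z^{>0}+\deg(\mf{l}\otimes\mc{O}+\mf{l}_z)=e(z,\xi).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
In (1), $\mf{s}_z$ contains a non-zero semisimple element by Lemma \ref{lem.s}, and we apply Proposition \ref{prop.infinite}.

For (2), let $e$ be the maximum of $e(z,\xi)$ over $0\neq\xi\in\mf{s}_z$. If $\xi_s$ is the semisimple part of $\xi$, then $\ad\xi_s$ is a polynomial in $\ad\xi$ without constant term, so $\mc{T}_\xi\subseteq\mc{T}_{\xi_s}$. The maximum is therefore attained at an element that is semisimple or nilpotent. Under either hypothesis of (2), this element satisfies (S) or (N). By Proposition \ref{prop.infinite}, $H^{d-e}(V)$ is infinite dimensional for small $V$. Theorem \ref{thm.range} then gives $e(V)\geq e$.

Conversely, $\mbb{P}(\mf{g})(E)$ is compact, so the projection $I\to|\M|$ is closed. By Lemma \ref{lem.semicontinuous}, for small $V$ we have $e(z',\xi')\leq e$ for all $(z',\xi')\in I$ with $z'\in V$. If $\mf{s}_z$ has no non-zero nilpotent element, then for small $V$ the same holds for all these $\mf{s}_{z'}$, because the nilpotent cone is closed. In that case every $\xi'$ is semisimple, by Lemma \ref{lem.s}. So Lemma \ref{lem.trdeg} applies under either hypothesis, and gives $e(V)\leq e$.

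Thus $e(V)=e$ and $H^{d-e(V)}(V)$ is infinite dimensional. So is $H_c^{d+e(V)}(V)$, by the duality used at the end of \S\ref{s.range}.
\end{proof}

\end{document}
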